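\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\newcommand{\sEnd}{\underline{\operatorname{End}}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
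\DeclareMathOperator{\CM}{CM}

\begin{document}

\title{Cluster modular groups of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cluster modular group of every Grassmannian $\Gr(k,n)$. Apart from some finite types, where the answer was known, it is a central extension of the mapping class group of a sphere with $d=\gcd(k,n)$ punctures and two cone points of orders $k/d$ and $(n-k)/d$. The kernel is generated by the twist. In particular, the group is generated by the twist, the cyclic shift and the braid symmetries, as conjectured by Fraser, and we give a presentation of it. The proof turns modules in the Grassmannian cluster category into curves on the Milnor fiber of $x^k=y^{n-k}$. We also classify the spherical objects of this category by arcs, show that all of them are cluster variables, and prove that every autoequivalence permutes the cluster variables.
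\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To each cluster algebra \cite{FZ}, Fock and Goncharov \cite{FG} attached a discrete group of symmetries, its {\sl cluster modular group}. This group plays the role of the mapping class group in higher Teichm\"uller theory. It is known in finite type, and for cluster algebras from surfaces it is essentially the mapping class group of the surface \cite{ASS,BS}. In general it is hard to compute. An element is a sequence of mutations that returns to the initial quiver, and there are usually infinitely many quivers through which it can pass.

Grassmannians are the basic test case. Scott \cite{Sco} showed that $\CC[\Gr(k,n)]$ is a cluster algebra. Hernandez and Leclerc \cite{HL} related it to representations of $U_q(\widehat{\mathfrak{sl}_k})$, and Chang, Duan, Fraser and Li \cite{CDFL} used this relation to label the cluster variables by tableaux and to give formulas for them. As they point out, the combinatorics of the clusters is still poorly understood once $k\ge 3$.

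Three kinds of symmetries of this cluster algebra are known. The first is the cyclic shift $\rho$. The second is the Donaldson--Thomas transformation $\delta$, a version of the twist of Marsh and Scott \cite{MS}. The third was found by Fraser \cite{Fra}: when $d=\gcd(k,n)\ge 2$, there are symmetries $\sigma_i$, $i\in\ZZ/d$, which together with $\rho$ give an action of the extended affine braid group on $d$ strands. Related actions appear in \cite{GS,CG}.

Fraser conjectured that the known symmetries generate the cluster modular group \cite[Section 8]{Fra}. He proved this for $\Gr(3,9)$ and $\Gr(4,8)$, using that their mutation classes are finite. To our knowledge, the group has not been determined for any Grassmannian with an infinite mutation class. We determine it in all cases.

Put $l=n-k$. Since $\Gr(k,n)\cong\Gr(l,n)$, and since finite type is covered by \cite{ASS}, we assume throughout that
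\[
3\le k\le l,\qquad (k,l)\ne(3,3).
\]
Let $\cG$ be the cluster modular group of $\Gr(k,n)$. Let $\cO$ be the sphere with $d$ punctures and two cone points of orders $k/d$ and $l/d$, where a cone point of order $1$ counts as an ordinary point. Its mapping class group $\Mod(\cO)$ consists of the isotopy classes of orientation-preserving homeomorphisms that permute the punctures and fix each cone point.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:A}
The group $\cG$ is generated by $\delta$, $\rho$ and the $\sigma_i$. There is a central extension
\[
1\longrightarrow \langle\delta\rangle\cong\ZZ/(2n/d)\longrightarrow \cG\longrightarrow \Mod(\cO)\longrightarrow 1,
\]
in which $\rho$ maps to a rotation and each $\sigma_i$ maps to a half twist.
\end{theorem}

This also determines all the relations, and in particular the kernel of the braid group action.

\begin{theorem}[Section \ref{subsec:presentation}]\label{thm:B}
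If $d=1$, then $\cG$ is cyclic of order $2n$. If $d\ge2$, then $\cG$ has generators $\delta,\rho,\sigma_i$ $(i\in\ZZ/d)$ and the following defining relations.
\begin{enumerate}
\item[(R1)] $\rho\sigma_i\rho^{-1}=\sigma_{i+1}$. For $d\ge3$, also $\sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1}$, and $\sigma_i\sigma_j=\sigma_j\sigma_i$ when $j\ne i\pm1$.
\item[(R2)] $\delta$ is central, $\delta^2=\rho^{-k}$, and $\rho^n=1$.
\item[(R3)] $\sigma_1\sigma_2\cdots\sigma_{d-1}=\rho$, if $k$ divides $n$.
\item[(R4)] $\sigma_{d-1}\cdots\sigma_2\sigma_1=\rho^{-1}$, if $n=2k$.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\begin{tabular}{|l|c|c|c|}
\hline
Grassmannian & $d$ & order of $\delta$ & $\cG/\langle\delta\rangle$\\
\hline
$\Gr(3,n)$, $3\nmid n$ & $1$ & $2n$ & trivial\\
$\Gr(3,3r)$, $r\ge3$ & $3$ & $2r$ & $\mathrm{PSL}_2(\ZZ)$\\
$\Gr(4,4r+2)$, $r\ge2$ & $2$ & $4r+2$ & $\ZZ*\ZZ/2$\\
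$\Gr(k,rk)$, $r\ge3$ & $k$ & $2r$ & $k$-strand braid group modulo center\\
$\Gr(k,2k)$, $k\ge4$ & $k$ & $4$ & $\Mod(\text{sphere with $k$ punctures})$\\
\hline
\end{tabular}
\caption{Some cases of Theorem \ref{thm:A}.}
\end{table}

We work in the stable category $\cC$ of the Grassmannian cluster category of Jensen, King and Su \cite{JKS}. The cluster variables are the {\sl reachable} rigid indecomposable objects of $\cC$, and $\delta$ is the shift functor $[1]$, which has order $2n/d$. Put
\begin{equation}\label{eq:N}
N(X,Y)=\sum_{j\in\ZZ/(2n/d)}\dim\sHom(X,Y[j]).
\end{equation}
Serre duality gives $N(X,X)\ge2$ for $X\neq0$. We call $X$ {\sl spherical} if $N(X,X)=2$. The shifts of such an object form an exceptional cycle in the sense of \cite{BPP}. An {\sl arc} in $\cO$ is an isotopy class of simple arcs that join two different punctures and avoid the cone points.

\begin{theorem}[Proposition \ref{prop:arc} and Theorem \ref{thm:action}]\label{thm:C}
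Let $d\ge2$. There is a bijection $X\mapsto\alpha(X)$ from spherical objects of $\cC$, up to shift, to arcs in $\cO$. If $\alpha(X)\neq\alpha(Y)$, then $N(X,Y)$ is twice the number of interior crossings of the two arcs plus the number of their common endpoints. Every spherical object is a cluster variable, and is obtained from a Pl\"ucker coordinate by $\delta$, $\rho$ and the $\sigma_i^{\pm1}$.
\end{theorem}

\begin{corollary}[Theorem \ref{thm:main}]\label{cor:auto}
Every $\CC$-linear triangle autoequivalence of $\cC$ permutes the cluster variables, and acts on them as an element of $\cG$.
\end{corollary}

The objects of $\cC$ are graded Cohen--Macaulay modules over the curve $x^k=y^l$, and $\cC$ is wild in general. Our main tool is reduction modulo $xy$. It takes values in a tame category, whose relevant objects are closed curves on the Milnor fiber $\Sigma$ of the singularity. The reduction of a rigid module determines the module, and the vanishing of $\Ext^1$ can be read from the reductions (Proposition \ref{prop:reduction}). The orbifold $\cO$ is the quotient of $\Sigma$ by the monodromy. We show that a spherical object gives a figure-eight curve in $\cO$, drawn around an arc. The Pl\"ucker coordinates $P_{\{i\}\cup[i+2,i+k]}$ give the sides of a polygon through all the punctures. A symmetry carries this polygon to another one, and that determines a mapping class.

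Several of these ideas have a history. For modules of rank one, the reduction is the {\sl rim} of \cite{JKS}. The correspondence between spherical objects and arcs is modeled on Khovanov and Seidel \cite{KS}. The dictionary between band modules and curves is familiar for gentle algebras, and Opper used it to compute their autoequivalence groups \cite{HKK,Opp}. The appearance of the Milnor fiber is suggested by the mirror symmetry results of Lekili--Ueda and Habermann \cite{LU,Hab}. We do not use these theories, and we prove the intersection formula that we need directly.

We do not prove the reachability conjecture, which predicts that all rigid indecomposable objects of $\cC$ are cluster variables. Its counterpart for real prime modules is due to Hernandez and Leclerc \cite{HL}; see \cite{Sak} for the acyclic case. Theorem \ref{thm:C} proves it for spherical objects, and Corollary \ref{cor:auto} shows that no counterexample can be obtained by applying an autoequivalence to a cluster variable.

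The paper is organized as follows. Section \ref{sec:category} recalls the category $\cC$ and the braid symmetries. Section \ref{sec:curves} attaches curves to modules. Section \ref{sec:arcs} attaches arcs to spherical objects. Section \ref{sec:braid} identifies the braid symmetries with half twists. Section \ref{sec:group} computes $\cG$, and Section \ref{sec:examples} gives an application and examples.

\subsection*{Notation}
\begin{itemize}
\item $l=n-k$, $d=\gcd(k,l)$, and $m=kl/d$.
\item $R=\CC[[x,y]]/(x^k-y^l)$, $t=xy$, $\Lambda=R/(t)$, and $\overline X=X/tX$.
\item $\cR$ the set of cluster variables, viewed as objects of $\cC$; $L_I$ the object of the Pl\"ucker coordinate $P_I$; and $B_i=L_{\{i\}\cup[i+2,i+k]}$.
\item $\Sigma$ the Milnor fiber, $h$ its monodromy, and $\cO=\Sigma/\langle h\rangle$.
\item $\gamma_X$ the curve and $\alpha(X)$ the arc of $X$; $\tau_\alpha$ the half twist along $\alpha$.
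\end{itemize}

\section{The Grassmannian cluster category}\label{sec:category}

We fix conventions, list the properties of a symmetry that the proof uses, and show that a symmetry is determined by its values on $n$ Pl\"ucker coordinates.

\subsection{Cluster automorphisms}
We index Pl\"ucker coordinates $P_I$ by $k$-subsets $I\subset\ZZ/n$. The frozen ones correspond to cyclic intervals. In this paper cluster variables are non-frozen, and quivers have only mutable vertices.

A {\sl cluster automorphism} is a permutation of the cluster variables that carries each cluster to a cluster and induces an isomorphism of their quivers. These permutations form the group $\cG$. A quasi-automorphism in the sense of \cite{Fra} sends each cluster variable to a cluster variable times a Laurent monomial in frozen variables, and so defines an element of $\cG$.

\subsection{The category}
Grade $R$ by $\ZZ/n$, with $\deg x=1$ and $\deg y=-1$. The degree zero part is $\CC[[t]]$. Let $\CM$ be the category of finitely generated graded $R$-modules that are free over $\CC[[t]]$. All graded pieces of such a module have the same rank, called the {\sl rank} of the module.

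The rank one modules are the $L_I$. Each graded piece of $L_I$ is $\CC[[t]]$. The maps $x\colon (L_I)_{i-1}\to(L_I)_i$ and $y\colon(L_I)_i\to(L_I)_{i-1}$ are $1$ and $t$ if $i\in I$, and are $t$ and $1$ otherwise. Let $\rho$ be the functor that raises degrees by one, so that $\rho L_I=L_{I+1}$.

The category $\CM$ is Frobenius. We write $\cC$ for its stable category and $\sHom$ for stable morphisms, and we represent objects of $\cC$ by modules without projective summands. We use the following facts.
\begin{itemize}
\item The category $\cC$ is Hom-finite and $2$-Calabi--Yau \cite{JKS}. It is the graded singularity category of $R$ \cite{Buc}, so every finitely generated graded module defines an object of $\cC$. The functor $[-1]$ is the syzygy, and $[2]=\rho^{-k}$ because $R$ is a hypersurface of degree $k$.
\item The cluster character is a bijection from the set $\cR$ of reachable rigid indecomposable objects to the set of cluster variables. It respects clusters, quivers and mutations. It sends $L_I$ to $P_I$, and a module of rank $r$ to a cluster variable of degree $r$ \cite{JKS}.
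\item The shift of a reachable cluster-tilting object is reachable \cite{GLS,MS}. Hence $[1]$ defines an element $\delta\in\cG$.
\end{itemize}
If $X,Y\in\cR$ are exchanged by a mutation, then $\dim\Ext^1(Y,X)=1$. The non-split triangle $X\to Z\to Y\to X[1]$ is called an {\sl exchange triangle}. Its middle term is one of the two monomials of the exchange relation, with frozen variables omitted.

\begin{definition}
A {\sl symmetry} is an injective map $\phi$ from $\cR$ to the set of isomorphism classes of indecomposable objects of $\cC$, with the following properties.
\begin{enumerate}
\item[(S1)] $\phi(X[1])=(\phi X)[1]$.
\item[(S2)] $\dim\sHom(\phi X,\phi Y)=\dim\sHom(X,Y)$.
\item[(S3)] For each exchange triangle $X\to\bigoplus Z_j\to Y\to X[1]$ there is a non-split triangle $\phi X\to\bigoplus\phi Z_j\to\phi Y\to\phi X[1]$.
\end{enumerate}
\end{definition}

\begin{lemma}
Elements of $\cG$ and $\CC$-linear triangle autoequivalences of $\cC$ are symmetries. In particular, $\delta$ is central in $\cG$.
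\end{lemma}

\begin{proof}
This is clear for autoequivalences. An element $\phi\in\cG$ preserves $g$-vectors and $F$-polynomials, because they depend only on a quiver and a sequence of mutations. With respect to a cluster containing $X$, the object $X[1]$ is the cluster variable whose $g$-vector is opposite to that of $X$. This gives (S1). With respect to the same cluster, $\dim\Ext^1(X,Y)$ is the degree of the $F$-polynomial of $Y$ in the variable attached to $X$ \cite[Section 6]{FK}. Together with (S1), this gives (S2). Finally, the middle term of an exchange triangle is read from the arrows of the quiver, which gives (S3).
\end{proof}

\subsection{The objects \texorpdfstring{$B_i$}{Bi}}
For $X\in\cC$, call the degrees of the minimal generators of $X$ its {\sl peaks}, and those of $X[-1]$ its {\sl valleys}. The peaks of $L_I$ are the $j\notin I$ with $j+1\in I$. Its valleys are the $j\in I$ with $j+1\notin I$. If $I$ consists of two intervals, then $L_I[-1]$ is the rank one module whose peaks are the valleys of $L_I$. Its intervals and gaps have the same lengths as those of $I$.

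Put $B_i=L_{\{i\}\cup[i+2,i+k]}$ for $i\in\ZZ/n$. It has peaks $i\pm1$ and valleys $i,i+k$, and
\[
B_i[-1]=L_{[i+1,i+k-1]\cup\{i+k+1\}}.
\]
These are fundamental Pl\"ucker coordinates in the sense of \cite{CDFL}, up to cyclic shift. The $2n$ objects $B_i,B_i[1]$ are distinct. They are exactly the $L_I$ for which $I$ has two intervals, and both an interval and a gap of length one. It follows that the shifts of $B_i$ have period exactly $2n/d$, which is the order of $\delta$.

The module $B_i$ is the syzygy of the simple module in degree $i$. Hence $\dim\sHom(X,B_i[1])$ and $\dim\sHom(X,B_i[2])$ are the multiplicities of $i$ as a peak and as a valley of $X$. Therefore
\begin{equation}\label{eq:NB}
N(X,B_i)=\#\{\text{peaks and valleys of $X$ congruent to $i$ modulo $d$}\}.
\end{equation}
In particular, $B_i$ is spherical when $d\ge2$. For $j\not\equiv i \pmod d$, the number $N(B_j,B_i)$ counts the signs for which $j\pm1\equiv i \pmod d$.

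\begin{lemma}\label{lem:cycle}
Let $\chi$ be a permutation of the $2n$ objects $B_i,B_i[1]$ that commutes with the shift and preserves $\dim\Ext^1$. Then there are $c$, $s$ and $\eta=\pm1$ such that $\chi B_i=B_{c+\eta i}[s]$ for all $i$. If $n\ne2k$, then $\eta=1$.
\end{lemma}

\begin{proof}
Among these objects, those with a nonzero extension with $B_i$ are $B_{i\pm1}$ and $B_i[\pm1]$. So $\chi$ sends the $n$-cycle $B_0,B_1,\dots$ to a shift of itself, by a rotation or a reflection. A reflection is compatible with $B_i[2]=B_{i-k}$ only if $2k\equiv0\pmod n$.
\end{proof}

\begin{lemma}\label{lem:rigidity}
If a symmetry $\phi$ and an element $\psi\in\cG$ agree on all $B_i$, then $\phi=\psi$.
\end{lemma}

\begin{proof}
Put $W_{a,b,i}=L_{[i-a+1,i]\cup[i+b+1,i+b+k-a]}$. This module is projective if $a\in\{0,k\}$ or $b\in\{0,l\}$, and $W_{1,1,i}=B_i$. For $0<a<k$ and $0<b<l$ we have the three-term Pl\"ucker relation
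\begin{equation}\label{eq:Tsystem}
W_{a,b,i}\,W_{a,b,i+1}=W_{a,b+1,i}\,W_{a,b-1,i+1}+W_{a+1,b,i+1}\,W_{a-1,b,i}.
\end{equation}
It is an exchange relation by \cite{OPS}. If $\phi$ and $\psi$ agree on both objects on the left, then by (S3) they agree on the middle term of each exchange triangle. By induction on $a+b$, they agree on all $W_{a,b,i}$. These objects include a cluster, namely the initial cluster of \cite{Sco}.

Suppose that $\phi$ and $\psi$ agree on a cluster $T$, and let $Y$ be obtained by mutating $X\in T$. Then $\phi Y$ is rigid, is not in $\psi T$, and has no extensions with $\psi(T\setminus\{X\})$. The only such indecomposable object is $\psi Y$ \cite{IY}. So $\phi=\psi$ on $\cR$.
\end{proof}

\subsection{The braid symmetries}
Let $d\ge2$. Represent a point of $\Gr(k,n)$ by vectors $v_j\in\CC^k$, $j\in\ZZ$, with $v_{j+n}=(-1)^{k-1}v_j$. Fraser's map $\sigma_i$ replaces the pair $(v_j,v_{j+1})$ by $(v_{j+1},w_j)$ for every $j\equiv i\pmod d$, where
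\[
v_{j+1}\wedge w_j=v_j\wedge v_{j+1},\qquad w_j\in\operatorname{span}(v_{j+2},\dots,v_{j+k}).
\]
By \cite[Theorem 5.3]{Fra}, pullback along this map defines an element $\sigma_i\in\cG$, and the relations (R1) hold. Put
\begin{align*}
U_i&=L_{\{i\}\cup[i+3,i+k+1]}, & Z_i^+&=L_{[i,i+k-3]\cup\{i+k-1,\,i+k+1\}},\\
V_i&=L_{[i,i+1]\cup[i+3,i+k]}, & Z_i^-&=L_{\{i,\,i+2\}\cup[i+4,i+k+1]}.
\end{align*}
By \eqref{eq:Tsystem}, $U_i$ and $V_i$ are the middle terms of the two exchange triangles between $B_i$ and $B_{i+1}$.

\begin{lemma}\label{lem:formulas}
Let $i\in\ZZ/n$. Then $\sigma_iB_i=B_i[-1]$. If $d\ge3$, then
\[
\sigma_iB_{i+1}=V_i,\qquad \sigma_{i+1}B_i=U_i,\qquad \sigma_iU_i=B_{i+1},\qquad \sigma_{i+1}V_i=B_i,
\]
and $\sigma_iB_j=B_j$ for $j\not\equiv i,i\pm1 \pmod d$. If $d=2$, then $\sigma_iZ_i^-=B_{i+1}$ and $\sigma_i(B_{i-1}[-1])=Z_i^+$.
\end{lemma}

\begin{proof}
The substitution preserves the wedge product of each pair, and replaces the first vector of a pair by the second. This gives every formula except those for $\sigma_iB_{i+1}$ and $\sigma_{i+1}B_i$. We treat these two up to signs and frozen factors.

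We have $\sigma_iB_{i+1}=\det(w_i,v_{i+3},\dots,v_{i+k+1})$. This is the coefficient of $v_{i+2}$ in the expansion of $w_i$ in $v_{i+2},\dots,v_{i+k}$. That coefficient is also $\det(v_{i+1},w_i,v_{i+3},\dots,v_{i+k})=V_i$.

Next, $\sigma_{i+1}B_i=\det(v_i,w_{i+1},v_{i+3},\dots,v_{i+k})$. The coefficient of $v_{i+k+1}$ in $w_{i+1}$ is a ratio of frozen variables, as one sees by wedging $w_{i+1}$ with $v_{i+2}\wedge\dots\wedge v_{i+k}$. So this determinant is $U_i$.
\end{proof}

\section{Modules and curves}\label{sec:curves}

We reduce modules modulo $t$, and we compute morphisms between the reductions by counting crossings of curves.

\subsection{Reduction modulo \texorpdfstring{$t$}{t}}
The algebra $\Lambda=\CC[x,y]/(xy,x^k-y^l)$ is self-injective, with socle spanned by $x^k=y^l$.

\begin{proposition}\label{prop:reduction}
Let $X,Y\in\CM$ have ranks $r,s$. Then $\dim\Hom(\overline X,\overline Y)\ge rs$, with equality if and only if $\Ext^1(X,Y)=0$. If $X$ is rigid and $\overline X\cong\overline Y$, then $X\cong Y$.
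\end{proposition}

\begin{proof}
After inverting $t$, graded $R$-modules are the same as vector spaces over $\CC((t))$. So $\Hom(X,Y)$ is free of rank $rs$ over $\CC[[t]]$. From $0\to Y\xrightarrow{t}Y\to\overline Y\to0$ we get an exact sequence
\[
0\to\Hom(X,Y)/t\Hom(X,Y)\to\Hom(\overline X,\overline Y)\to\Ext^1(X,Y)\xrightarrow{t}\Ext^1(X,Y).
\]
The first claim follows, since $t$ is nilpotent on $\Ext^1(X,Y)$.

If $X$ is rigid and $\overline X\cong\overline Y$, then $r=s$ and $\dim\Hom(\overline X,\overline Y)=r^2$. So $\Ext^1(X,Y)=0$, and the isomorphism lifts to a map $X\to Y$. The lift is an isomorphism by Nakayama's lemma.
\end{proof}

In rank one, this criterion for the vanishing of $\Ext^1$ is weak separation \cite{JKS}.

\subsection{Bands and the Milnor fiber}
Let $E=\ZZ/k\times\ZZ/l$, and grade $\Lambda$ by $E$, with $\deg x=(1,0)$ and $\deg y=(0,1)$. Let $\Gamma$ be the complete bipartite graph with edge set $E$, in which the edge $(a,b)$ joins the {\sl $x$-vertex} $b$ to the {\sl $y$-vertex} $a$. Order the edges counterclockwise by increasing $a$ at each $x$-vertex, and by increasing $b$ at each $y$-vertex.

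Let $\Sigma$ be the punctured oriented surface obtained by thickening this ribbon graph. It is the Milnor fiber of $x^k-y^l$. The group $E$ acts on it by translating the edges. The element $h=(1,1)$ has order $m\ge3$, and we fix a complete $E$-invariant hyperbolic metric of finite area.

A {\sl curve} is a primitive oriented free homotopy class in $\Sigma$, or equivalently a primitive closed walk in $\Gamma$ without backtracking. Write its edges as $p_1,q_1,p_2,q_2,\dots$, where each $p_s$ is traversed toward an $x$-vertex. We call the $p_s$ peaks and the $q_s$ valleys. Then
\[
q_s=p_s+(a_s,0)=p_{s+1}+(0,b_s),\qquad 0<a_s<k,\quad 0<b_s<l.
\]
For a curve $\gamma$ and $\lambda\in\CC^\times$, the {\sl band module} $M(\gamma,\lambda)$ has generators $g_s$ of degree $p_s$ and relations $r_s=x^{a_s}g_s-y^{b_s}g_{s+1}$. In the last relation, the second term is multiplied by $\lambda$.

Up to this scalar, the syzygies among the relations are $x^{k-a_s}r_s+y^{l-b_{s-1}}r_{s-1}$. Thus the syzygy of a band module is a band module for the reversed curve. The projective resolution is $2$-periodic, with one summand for each edge of the walk.

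For curves $\gamma',\gamma$, consider pairs of lifts to the universal cover of $\Gamma$, up to deck transformations. Let $i_0(\gamma',\gamma)$ count the pairs in which $\gamma'$ crosses $\gamma$ from right to left, and let $i_1(\gamma',\gamma)$ count those in which it crosses from left to right. Then $i=i_0+i_1$ is the geometric intersection number, and $i_0-i_1$ is the algebraic one. When the two curves coincide, each self-crossing is counted twice in $i$.

\begin{lemma}\label{lem:bands}
Let $M=M(\gamma,\lambda)$ and $M'=M(\gamma',\lambda')$. In the stable category of $E$-graded $\Lambda$-modules,
\[
\dim\sHom(M',M[j])=i_j(\gamma',\gamma)+\varepsilon\qquad(j=0,1),
\]
where $\varepsilon=1$ if $M'$ is isomorphic to $M$ or $M[1]$, and $\varepsilon=0$ otherwise.
\end{lemma}

\begin{proof}
Apply $\Hom(-,M)$ to the periodic resolution of $M'$. We get a $2$-periodic complex with a summand $M_e$ for each edge $e$ of the walk $\gamma'$. It is in even degree if $e$ is a peak and in odd degree if $e$ is a valley. Two consecutive edges $e,e'$ contribute maps $M_e\to M_{e'}$ and $M_{e'}\to M_e$. Each is a nonzero multiple of the power of $x$ or $y$ that turns counterclockwise from one edge to the other around their common vertex.

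Let $\tilde\gamma$ be a lift of $\gamma$. Its {\sl support} consists of its own edges, the edges on its right at each of its $x$-vertices, and the edges on its left at each of its $y$-vertices. The module $M$ has a basis indexed by the pairs consisting of a lift and an edge in its support, up to deck transformations. So the complex is a direct sum over the orbits of pairs $(\tilde\gamma',\tilde\gamma)$. The summand for a pair has as its basis the edges of $\tilde\gamma'$ in the support of $\tilde\gamma$.

These edges are consecutive. Between two neighboring ones, exactly one of the two maps above is nonzero, since exactly one of the two turns stays between the peak and the valley of $\tilde\gamma$ at that vertex. The differential squares to zero, so the directions of these maps alternate.

Suppose first that the two lines are distinct, so that the summand is a finite zigzag. It is acyclic if it has an even number of edges. Otherwise its cohomology is one-dimensional, and lies in the degree of its first edge. We may assume that the lines meet, in a segment with $s\ge0$ edges. The zigzag consists of these $s$ edges, and possibly of the edges by which $\tilde\gamma'$ arrives and leaves.

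If $s$ is even, the two ends of the segment are vertices of the same type. The number of edges is then odd exactly when one of the two extra edges is in the support. If $s$ is odd, the ends have different types, and the number is odd exactly when both or neither are. In each case, this says that $\tilde\gamma'$ crosses $\tilde\gamma$. Suppose that $\tilde\gamma'$ arrives from the right. If it arrives at an $x$-vertex, the zigzag starts with the arriving edge. If it arrives at a $y$-vertex, the zigzag starts with the following edge. Both are peaks. For arrival from the left, the same reasoning gives a valley.

The two lines coincide only if $\gamma'$ is $\gamma$ or its reverse, and then for a single orbit of pairs. After replacing $M$ by $M[1]$ if necessary, assume that $\gamma'=\gamma$. The summand is a cyclic zigzag. It is given by a square matrix of corank $1$ if $\lambda'=\lambda$, and of corank $0$ otherwise. This is the term $\varepsilon$.
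\end{proof}

\subsection{The curve of a brick}
Let $\LL=\ZZ^2/\ZZ(k,-l)$, and grade $\CC[x,y]/(x^k-y^l)$ by $\LL$. The quotient of $\LL$ by $\deg t=(1,1)$ is $\ZZ/n$. Its quotient by $c=(k,0)$ is $E$.

By \cite[Proposition 6.1]{KMV}, a rigid module over the completion of a noetherian graded algebra with finite-dimensional pieces is the completion of a graded module. Apply this to the skew group algebra of $\ZZ/n$ over $R$, with $\deg x=l$ and $\deg y=k$. It shows that the grading of any rigid $X\in\CM$ lifts to $\LL$. We choose such lifts, which may be translated by multiples of $(1,1)$.

For $j\in\ZZ/2$ and $p\in\ZZ/m$, let $H^j_p(X,Y)$ be the dimension of the space of stable $R$-linear maps $X\to Y[j]$ of $E$-degree $ph$. The functor $[2]$ is translation by $c$, which has order $n/d$ in $\ZZ/n$. Hence
\[
N(X,Y)=\sum_{j,p}H^j_p(X,Y).
\]
Call $X$ a {\sl rigid brick} if $\Ext^1(X,X)=0$ and $\sEnd(X)=\CC$. Spherical objects are rigid bricks, because $2n/d\ge4$ and $\sHom(X,X[2])$ is dual to $\sEnd(X)$.

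\begin{proposition}\label{prop:curve}
Let $X$ and $Y$ be rigid bricks.
\begin{enumerate}
\item As an $E$-graded module, $\overline X$ is a band module for a curve $\gamma_X$.
\item If $\gamma_Y$ is $h^p\gamma_X$ or its reverse, then $Y$ is a shift of $X$.
\item Let $\varepsilon_p=1$ if $h^p\gamma_X$ and $\gamma_Y$ agree up to orientation, and $\varepsilon_p=0$ otherwise. Then
\begin{equation}\label{eq:HI}
H^j_p(X,Y)+H^{j+1}_{p-1}(X,Y)=i_j(h^p\gamma_X,\gamma_Y)+\varepsilon_p.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
A complete resolution of $X$ reduces to a complete resolution of $\overline X$. So there is a long exact sequence
\[
\cdots\xrightarrow{t}\sHom(X,Y[j])\to\sHom(\overline X,\overline Y[j])\to\sHom(X,Y[j+1])\xrightarrow{t}\cdots,
\]
and it holds in every degree. Since $X$ is a brick, $t$ acts as zero.

(1) The sequence gives $\sEnd(\overline X)=\CC$. The module $\overline X$ has no free summand, since such a summand would lift to $X$. Thus $\overline X$ is indecomposable, and it is killed by the socle of $\Lambda$. So it is an $\LL$-graded module over the string algebra $\CC[x,y]/(xy,x^k,y^l)$. By \cite{GP,BR}, it is a string module, or a band module whose parameter is a Jordan block.

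Since $x$ is injective on $X$, we have $\ker x=\operatorname{im}y$ on $\overline X$. This excludes strings, for which the ranks of $x$ and $y$ add up to one less than the dimension. A map through a projective module has image in the radical, so $\sEnd(\overline X)=\CC$ forces the Jordan block to have size one. Finally, the walk is primitive in $\Gamma$: it closes up in $\LL$, and hence so would any root of it.

(2) After shifting and regrading $Y$, the modules $\overline X$ and $\overline Y$ are $\LL$-graded bands for the same walk. Suppose that their parameters differ. By the description of maps between band modules \cite{Kra}, we then have $\dim\Hom(\overline X,\overline Y)=\dim\End(\overline X)-1$. This is less than the square of the rank, which contradicts Proposition \ref{prop:reduction}. So $\overline X\cong\overline Y$, and $X\cong Y$.

(3) By the long exact sequence, the left side of \eqref{eq:HI} is the dimension of the space of stable maps $\overline X\to\overline Y[j]$ of degree $ph$. Apply Lemma \ref{lem:bands}. The proof of (2) shows that $\varepsilon=\varepsilon_p$.
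\end{proof}

Summing \eqref{eq:HI} over $j$ and $p$ gives
\begin{equation}\label{eq:2N}
2N(X,Y)=\sum_{p\in\ZZ/m}\bigl(i(h^p\gamma_X,\gamma_Y)+2\varepsilon_p\bigr).
\end{equation}

\section{Spherical objects and arcs}\label{sec:arcs}

In this section and the next one, $d\ge2$. We show that the curve of a spherical object is determined by an arc.

\subsection{The orbifold}
The quotient of $\Gamma$ by $h$ has two vertices $o_x,o_y$ and $d$ edges $e_i$, $i\in\ZZ/d$. Here $e_i$ is the image of the edges $(a,b)$ with $a-b\equiv i$. There is a puncture between any two consecutive edges. So $\Sigma/\langle h\rangle$ is the orbifold $\cO$, and $o_x,o_y$ have orders $k/d,l/d$.

The monodromies of the cover $\Sigma\to\cO$ along small clockwise loops are
\begin{equation}\label{eq:monodromy}
(1,1)\ \text{at each puncture},\qquad(-d,0)\ \text{at }o_x,\qquad(0,-d)\ \text{at }o_y.
\end{equation}
It follows that every element of $\Mod(\cO)$ lifts to a homeomorphism of $\Sigma$ that commutes with $h$.

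Let $\alpha_i$ be the arc that crosses $e_i$ once and misses the other edges. These arcs are the sides of a polygon through all the punctures, with $o_x$ on one side and $o_y$ on the other. Translation by $(1,0)$ induces a rotation $\bar\rho$ of $\cO$ with $\bar\rho\alpha_i=\alpha_{i+1}$. The group $\Mod(\cO)$ is generated by $\bar\rho$ and the half twists along the $\alpha_i$ \cite{KP}. An element that fixes every $\alpha_i$ is trivial, since each side of the polygon is a disk with at most one cone point.

Let $\alpha$ be an arc. The complement of a small neighborhood of $\alpha$ contains at least two punctures or cone points, and these are not just two cone points of order $2$. This is where we use $(k,l)\ne(3,3)$. The boundary of the neighborhood is therefore isotopic, away from the cone points, to a simple closed geodesic $\partial\alpha$ (see \cite{TWZ}).

This geodesic bounds a twice-punctured disk $\Delta_\alpha$. Inside $\Delta_\alpha$ there is a figure-eight geodesic $8_\alpha$, whose two loops go around the two punctures. The arc can be recovered from $8_\alpha$. For different arcs $\alpha,\beta$ in minimal position, put
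\[
I(\alpha,\beta)=2\,\#\{\text{interior crossings}\}+\#\{\text{common endpoints}\}.
\]
By the bigon criterion \cite{FM}, the intersection number of $\partial\alpha$ and $\partial\beta$ is $2I(\alpha,\beta)$.

\begin{lemma}\label{lem:eights}
If $\alpha\ne\beta$, then $8_\alpha$ and $8_\beta$ cross exactly $2I(\alpha,\beta)$ times.
\end{lemma}

\begin{proof}
Figure eights drawn close to the arcs cross $2I(\alpha,\beta)$ times, and geodesics minimize the number of crossings. For the opposite inequality, consider a geodesic segment that traverses $\Delta_\alpha$. It cannot stay in the annulus between $\partial\alpha$ and $8_\alpha$, since it would then be homotopic into $\partial\alpha$. So it crosses $8_\alpha$ at least twice. Hence any closed geodesic crosses $8_\alpha$ at least as often as it crosses $\partial\alpha$. Applying this twice gives
\[
\#(8_\alpha\cap8_\beta)\ge\#(\partial\alpha\cap8_\beta)\ge\#(\partial\alpha\cap\partial\beta)\ge 2I(\alpha,\beta).\qedhere
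\]
\end{proof}

\subsection{The arc of a spherical object}

\begin{proposition}\label{prop:arc}
If $X$ is spherical, then $\gamma_X$ is simple, and it is a lift of $8_\alpha$ for a unique arc $\alpha=\alpha(X)$. Two spherical objects have the same arc if and only if they are shifts of each other. If their arcs are different, then $N(X,Y)=I(\alpha(X),\alpha(Y))$.
\end{proposition}

\begin{proof}
Put $\gamma=\gamma_X$, and take $Y=X$ in \eqref{eq:2N}. The total is $4$. The term $p=0$ is at least $2$. The term $p=1$ is positive, by \eqref{eq:HI} and $H^0_0(X,X)\ne0$. By symmetry, so is the term $p=-1$. Since $m\ge3$, these account for the whole sum. So $\gamma$ is simple, it meets each of $h^{\pm1}\gamma$ once, and it is disjoint from its other translates.

Represent $\gamma$ by a geodesic. It avoids the branch points, because $h$ has no fixed point and $\gamma$ meets only $h^{\pm1}\gamma$. Its image in $\cO$ is therefore a closed curve with exactly one double point. The two loops of this curve have monodromies $h$ and $h^{-1}$. They go around two disjoint disks in opposite senses. So the clockwise boundaries of both disks have the same monodromy $\eta(1,1)$, where $\eta=\pm1$.

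Suppose that one of the disks contains $p$ punctures. Let $\epsilon_x,\epsilon_y\in\{0,1\}$ record whether it contains $o_x,o_y$. By \eqref{eq:monodromy},
\[
p-d\epsilon_x\equiv\eta\pmod k,\qquad p-d\epsilon_y\equiv\eta\pmod l.
\]
If $\eta=-1$, then both disks have $p=d-1$. This forces $d=2$ and $k\ge4$, and then both disks contain $o_x$, which is impossible. So $\eta=1$, and both disks have $p=1$. The congruences now show that a disk can contain $o_x$ or $o_y$ only if that point has order $1$. Thus the image of $\gamma$ is $8_\alpha$ for some arc $\alpha$.

Shifting or regrading $X$ reverses or translates $\gamma$, and does not change $\alpha$. The converse is Proposition \ref{prop:curve}(2). If the arcs of $X$ and $Y$ are different, then the right side of \eqref{eq:2N} counts the crossings of their figure eights. The last claim follows from Lemma \ref{lem:eights}.
\end{proof}

\begin{example}\label{ex:arcs}
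The curve of $B_i$ runs along $e_{i-1},e_i,e_{i+1},e_i$. It goes around the two punctures next to $e_i$, in opposite senses. So $\alpha(B_i)=\alpha_i$. More generally, $\alpha(\rho X)=\bar\rho\,\alpha(X)$.

Let $d\ge3$. The objects $U_i,V_i$ are spherical by Lemma \ref{lem:formulas}. Their curves go around the two outer endpoints of $\alpha_i\cup\alpha_{i+1}$. The curve of $V_i$ runs along $e_{i-1},e_{i+1},e_{i+2},e_i$, and makes its two turns of length two at $o_x$. The curve of $U_i$ makes them at $o_y$. So $\alpha(V_i)$ and $\alpha(U_i)$ complete $\alpha_i,\alpha_{i+1}$ to an empty triangle, on the side of $o_x$ and of $o_y$ respectively. We choose the handedness of half twists so that
\begin{equation}\label{eq:UV}
\alpha(V_i)=\tau_{\alpha_i}\alpha_{i+1},\qquad\alpha(U_i)=\tau_{\alpha_{i+1}}\alpha_i.
\end{equation}
\end{example}

\section{The braid group action}\label{sec:braid}

We show that $\sigma_i$ acts on arcs as the half twist $\tau_i=\tau_{\alpha_i}$.

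\subsection{Extensions}

\begin{lemma}\label{lem:surgery}
Let $X\to Z\to Y\to X[1]$ and $X'\to Z'\to Y'\to X'[1]$ be non-split triangles of spherical objects, with $N(Y,X)=N(Y',X')=1$. If $\Phi\in\Mod(\cO)$ sends $\alpha(X),\alpha(Y)$ to $\alpha(X'),\alpha(Y')$, then it sends $\alpha(Z)$ to $\alpha(Z')$.
\end{lemma}

\begin{proof}
Choose the gradings so that the first triangle is graded. Then $H^1_0(Y,X)=1$, and all other $H^j_p(Y,X)$ vanish. By \eqref{eq:HI}, the only translates of $\gamma_Y$ that meet $\gamma_X$ are $\gamma_Y$ and $h\gamma_Y$, and $\gamma_Y$ crosses $\gamma_X$ once, from left to right. Since $m\ge3$, these conditions determine the pair $(\gamma_X,\gamma_Y)$ from the two arcs, up to translating or reversing both curves together. They are preserved by a lift of $\Phi$. So it is enough to show that $\gamma_Z$ is the oriented smoothing of $\gamma_X\cup\gamma_Y$.

The reductions $\overline X,\overline Z,\overline Y$ form a triangle in the stable category of $\Lambda$. Apply $\sHom(M(\gamma',\lambda'),-)$, where $\gamma'$ is any curve and $\lambda'$ is generic. By Lemma \ref{lem:bands} and the periodic long exact sequence,
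\[
i(\gamma',\gamma_Z)\le i(\gamma',\gamma_X)+i(\gamma',\gamma_Y),
\]
and the algebraic intersection number with $\gamma'$ is additive.

A regular neighborhood $S$ of $\gamma_X\cup\gamma_Y$ is a one-holed torus. Taking $\gamma'=\partial S$ shows that $\gamma_Z$ can be made disjoint from $\partial S$. Taking $\gamma'=\gamma_X$ and $\gamma'=\gamma_Y$ shows that $\gamma_Z$ lies in $S$ and has homology class $[\gamma_X]+[\gamma_Y]$ there. A simple curve in $S$ with this class is the oriented smoothing.
\end{proof}

\begin{lemma}\label{lem:words}
Let $d\ge3$, let $\phi$ be a symmetry, and put $\beta_i=\alpha(\phi B_i)$. Let $b$ be a word in the $\sigma_i^{\pm1}$, and let $b_\beta$ be the same word in the $\tau_{\beta_i}^{\pm1}$. Then $\alpha(\phi bB_j)=b_\beta\beta_j$ for all $j$.
\end{lemma}

\begin{proof}
By (S1) and (S2), $\phi$ preserves $N$. So the objects $\phi B_i$ are spherical, the $d$ arcs $\beta_i$ are distinct, and $I(\beta_i,\beta_j)=I(\alpha_i,\alpha_j)$.

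We first claim that
\begin{equation}\label{eq:onestep}
\alpha(\phi\sigma_iB_j)=\tau_{\beta_i}\beta_j.
\end{equation}
If $j\not\equiv i\pm1$, then $\sigma_iB_j$ is a shift of $B_j$, and $\beta_j$ is equal to or disjoint from $\beta_i$. Both sides are then $\beta_j$. If $j\equiv i\pm1$, we may take $j=i\pm1$. The arcs $\beta_i,\beta_j$ meet only in one endpoint, so some $\Phi\in\Mod(\cO)$ sends $\alpha_i,\alpha_j$ to $\beta_i,\beta_j$. By Lemma \ref{lem:formulas}, $\sigma_iB_j$ is the middle term of an exchange triangle between $B_i$ and $B_j$. Now (S3), Lemma \ref{lem:surgery} and \eqref{eq:UV} give $\alpha(\phi\sigma_iB_j)=\Phi\tau_i\alpha_j=\tau_{\beta_i}\beta_j$.

Apply \eqref{eq:onestep} to the symmetry $\phi\sigma_i^{-1}$, which also sends $B_i$ to an object with arc $\beta_i$. This gives $\alpha(\phi\sigma_i^{-1}B_j)=\tau_{\beta_i}^{-1}\beta_j$. The lemma follows by induction on the length of $b$, applying these two formulas to $\phi b$ and using $\tau_{\Phi\beta}=\Phi\tau_\beta\Phi^{-1}$.
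\end{proof}

\subsection{Classification of spherical objects}

\begin{theorem}\label{thm:action}
Let $d\ge2$. Every spherical object is a shift of $bB_0$ for some $b\in\langle\rho,\sigma_i\rangle$, and every arc is the arc of a spherical object. For spherical $X$,
\[
\alpha(\sigma_iX)=\tau_i\,\alpha(X),\qquad\alpha(\rho X)=\bar\rho\,\alpha(X).
\]
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the set of arcs of the objects $bB_0$. By Proposition \ref{prop:arc}, the group $\langle\rho,\sigma_i\rangle$ acts on $\mathcal A$ and preserves $I$. We know that $\rho$ acts as $\bar\rho$. It suffices to show that $\sigma_i$ acts on $\mathcal A$ as $\tau_i$. Indeed, $\mathcal A$ is then stable under $\Mod(\cO)$, so it contains all arcs, and Proposition \ref{prop:arc} gives the other claims.

Suppose that $d\ge3$. By (R1), every arc in $\mathcal A$ is the arc of some $bB_j$, where $b$ is a word in the $\sigma_i^{\pm1}$ alone. Apply Lemma \ref{lem:words}, with $\phi$ the identity, to the words $b$ and $\sigma_ib$.

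Suppose that $d=2$, so that $k,l\ge4$. By (R1), it is enough to treat $\sigma_0$. The sphere has four marked points, so the curves $\partial\alpha$ are classified by slopes $p/q$, and $I(p/q,p'/q')=|pq'-p'q|$ for distinct slopes. Normalize so that $\alpha_0=1/0$ and $\alpha_1=1/2$. The half twists $\tau_0^{\pm1}$ change the slope by $\pm1$. The arcs with $I(\cdot,\alpha_0)=2$ are the arcs $\tau_0^r\alpha_1$, and $I(\tau_0^r\alpha_1,\alpha_1)=4|r|$ for $r\ne0$.

By Lemma \ref{lem:formulas}, $\sigma_0$ fixes $\alpha_0$, sends $\alpha(Z_0^-)$ to $\alpha_1$, and sends $\alpha_1$ to $\alpha(Z_0^+)$. By \eqref{eq:NB},
\[
N(Z_0^\pm,B_0)=2,\qquad N(Z_0^\pm,B_1)=4.
\]
So each of the arcs $\alpha(Z_0^\pm)$ is $\tau_0\alpha_1$ or $\tau_0^{-1}\alpha_1$.

These two arcs are different. The odd shifts of $Z_0^+$ have rank two, and its even shifts are rotations of it. No rotation of $Z_0^+$ is $Z_0^-$, because the long gap precedes the long interval in one index set and follows it in the other. Choose the handedness of half twists so that $\alpha(Z_0^\pm)=\tau_0^{\pm1}\alpha_1$.

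Then $\sigma_0$ and $\tau_0$ agree on three distinct slopes, and both preserve $|pq'-p'q|$. A slope is determined by the values of this pairing with three distinct slopes. So $\sigma_0$ and $\tau_0$ agree on $\mathcal A$.
\end{proof}

Together with Proposition \ref{prop:arc}, this proves Theorem \ref{thm:C}.

\section{The cluster modular group}\label{sec:group}

We now locate the images of the $B_i$ under an arbitrary symmetry, and deduce the main theorems.

\subsection{Generators}

\begin{lemma}\label{lem:polygon}
Let $d\ge2$, let $\phi$ be a symmetry, and put $\beta_i=\alpha(\phi B_i)$. There are $\Phi\in\Mod(\cO)$ and $\eta=\pm1$ such that $\beta_i=\Phi\alpha_{\eta i}$ for all $i$. If $n=2k$, we can take $\eta=1$.
\end{lemma}

\begin{proof}
The $\beta_i$ are distinct and $I(\beta_i,\beta_j)=I(\alpha_i,\alpha_j)$. So they are the sides of an embedded polygon through all $d$ punctures. If $n=2k$, there are no cone points, and any labeled polygon is the image of the standard one. In general it suffices to show that two cone points cannot lie on the same side.

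For $d=2$ this holds because $\beta_0\ne\beta_1$. Let $d\ge3$, and suppose that there are two cone points on the same side. The other side is an empty disk, so for one of the signs $\epsilon=\pm1$ we have
\[
\beta_0=\tau_{\beta_1}^\epsilon\cdots\tau_{\beta_{d-2}}^\epsilon\beta_{d-1}.
\]
Put $b=\sigma_1^\epsilon\cdots\sigma_{d-2}^\epsilon$. By Lemma \ref{lem:words} and Proposition \ref{prop:arc}, $\phi bB_{d-1}$ is a shift of $\phi B_0$. Since $\phi$ is injective, $bB_{d-1}$ is a shift of $B_0$. So the displayed identity also holds for the $\alpha_i$. This is false, because each side of the standard polygon contains a cone point.
\end{proof}

When $d=1$, the $B_i$ are not spherical, and we use a direct argument instead.

\begin{lemma}\label{lem:coprime}
If $d=1$, then every symmetry $\phi$ permutes the $2n$ objects $B_i,B_i[1]$.
\end{lemma}

\begin{proof}
The valleys of $B_i$ are $i$ and $i+k$, so $\sHom(B_i,B_j)=0$ unless $j\in\{i,i-k\}$. In particular $\sHom(\rho^{\pm1}B_i,B_i)=0$. Since $d=1$, the functors $\rho^{\pm1}$ are even shifts. Hence $X=\phi B_i$ also satisfies $\sHom(\rho^{\pm1}X,X)=0$.

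Thus multiplication by $x$, which is an injective map $\rho X\to X$, is zero in $\cC$. So $X$ is a direct summand of $X/xX$ in $\cC$. The module $X/xX$ is a sum of graded cyclic modules $\CC[y]/(y^b)$ with $1\le b\le l$. For $b=l$, this module is $R/(x)$, which is zero in $\cC$. For $b<l$, its syzygy is the ideal $(x,y^b)$. This ideal is some $L_I$, where $I$ consists of two intervals of lengths $1$ and $k-1$.

So $X$ is a shift of such an $L_I$, and is therefore itself of this form. The same argument with $y$ in place of $x$ shows that one of its gaps has length one. Hence $X$ is one of the $B_j,B_j[1]$.
\end{proof}

\begin{theorem}\label{thm:main}
Every symmetry belongs to the subgroup of $\cG$ generated by $\delta$, $\rho$ and the $\sigma_i$. There is a surjective homomorphism $\cG\to\Mod(\cO)$ with $\rho\mapsto\bar\rho$ and $\sigma_i\mapsto\tau_i$. Its kernel is the central subgroup $\langle\delta\rangle$, of order $2n/d$.
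\end{theorem}

\begin{proof}
Let $\phi$ be a symmetry. Suppose first that $d=1$. By Lemmas \ref{lem:coprime} and \ref{lem:cycle}, $\phi$ agrees with some $\rho^c\delta^s$ on the $B_i$. By Lemma \ref{lem:rigidity}, $\phi=\rho^c\delta^s$. Since $\delta^2=\rho^{-k}$ generates $\langle\rho\rangle$, we get $\cG=\langle\delta\rangle$. In this case $\Mod(\cO)$ is trivial.

Let $d\ge2$, and take $\Phi,\eta$ from Lemma \ref{lem:polygon}. By Theorem \ref{thm:action}, the objects $\phi B_i$ lie in $\cR$, and some $b\in\langle\rho,\sigma_i\rangle$ acts on arcs as $\Phi$. Then $b^{-1}\phi B_i$ has the arc $\alpha_{\eta i}$, so it is a shift of $B_{\eta i}$. By Lemma \ref{lem:cycle}, there are $c,s,\eta'$ with
\[
b^{-1}\phi B_i=B_{c+\eta'i}[s]\qquad\text{for all }i.
\]
If $n\ne2k$, then $\eta'=1$. If $n=2k$, then $d\ge4$ and $\eta=1$, and comparing arcs again gives $\eta'=1$. By Lemma \ref{lem:rigidity}, $\phi=b\rho^c\delta^s$. This proves the first claim.

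The group $\cG$ acts on the set of arcs, by Proposition \ref{prop:arc} and Theorem \ref{thm:action}. Its generators act as the identity, as $\bar\rho$, and as the $\tau_i$. Since $\Mod(\cO)$ acts faithfully on arcs, we obtain a surjection $\cG\to\Mod(\cO)$.

If $\phi$ is in the kernel, the argument above applies with $b=1$ and $\eta=1$, and gives $\phi=\rho^c\delta^s$. Since $\phi$ fixes $\alpha_0$, the integer $c$ is divisible by $d$. So $\rho^c\in\langle\rho^k\rangle=\langle\delta^2\rangle$.
\end{proof}

This proves Theorem \ref{thm:A} and Corollary \ref{cor:auto}.

\subsection{Relations}\label{subsec:presentation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The case $d=1$ is contained in Theorem \ref{thm:main}, so let $d\ge2$. The relations (R1) and (R2) hold in $\cG$ by Section \ref{sec:category}.

Suppose that $k$ divides $n$. Then $d=k\ge3$, and $o_x$ is an ordinary point. The product $\tau_1\cdots\tau_{d-1}$ sends $\alpha_i$ to $\alpha_{i+1}$ for $1\le i\le d-2$. It sends $\alpha_{d-1}$ to the arc that runs parallel to $\alpha_1\cup\dots\cup\alpha_{d-1}$ on the side of $o_x$, and this arc is $\alpha_0$. So the product agrees with $\bar\rho$ on a chain of arcs whose complement is a disk with at most one cone point. Therefore it equals $\bar\rho$.

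By Theorem \ref{thm:main}, $\sigma_1\cdots\sigma_{d-1}=\rho\delta^s$ for some $s$. By Lemma \ref{lem:formulas}, the left side sends $B_1$ to $\sigma_1U_1=B_2$. Hence $\delta^s=1$, which is (R3). If $n=2k$, then $o_y$ is also an ordinary point. The same argument, with $\sigma_2\sigma_1B_2=B_1$, gives (R4).

Let $\widetilde\cG$ be the group with the stated presentation. It surjects onto $\cG$. By (R2), its central subgroup $\langle\delta\rangle$ has order at most $2n/d$. The quotient $\widetilde\cG/\langle\delta\rangle$ is generated by $\rho$ and the $\sigma_i$, subject to (R1), the relation $\rho^d=1$, and (R3), (R4) where they apply.

The relations (R1) present the braid group of the annulus \cite{KP}. Adding $\rho^d=1$ gives the mapping class group of a sphere with $d$ permuted points and two fixed points \cite{CC}. Adding (R3) gives the braid group of the disk modulo its center. Adding (R4) as well gives the mapping class group of the sphere with $d$ punctures \cite{FM}. In each case the quotient is $\Mod(\cO)$. By Theorem \ref{thm:main}, the map $\widetilde\cG\to\cG$ is an isomorphism.
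\end{proof}

\section{Growth of degrees and examples}\label{sec:examples}

By Theorem \ref{thm:A}, the group $\cG$ is finite exactly when $d=1$. When $d\ge2$, the Nielsen--Thurston classification applies to its elements, and it controls the degrees of cluster variables. In the language of \cite{CDFL}, the degree is the number of columns of the tableau.

\begin{corollary}\label{cor:growth}
Let $d\ge2$. If $X$ is spherical, then
\[
\deg X+\deg X[-1]=\frac12\sum_{i\in\ZZ/d}N(X,B_i).
\]
If $\phi\in\cG$ maps to a pseudo-Anosov class with dilatation $\lambda$, then $\deg\phi^rX+\deg\phi^rX[-1]$ lies between two positive constant multiples of $\lambda^r$ for all $r\ge0$.
\end{corollary}

\begin{proof}
The left side of the formula is the rank of the projective cover of $X$, which is the number of peaks. A band has as many valleys as peaks, so the formula follows from \eqref{eq:NB}. Let $\Phi$ be the image of $\phi$. For large $r$, the number $N(\phi^rX,B_i)$ is half the intersection number of $\Phi^r\partial\alpha(X)$ with $\partial\alpha_i$. This is bounded above and below by positive multiples of $\lambda^r$ \cite[Chapter 14]{FM}.
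\end{proof}

\begin{example}
For $\Gr(3,9)$, Theorem \ref{thm:B} gives
\[
\cG=\langle\sigma_1,\sigma_2,\delta\mid\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2,\ \delta\text{ central},\ \delta^2=(\sigma_1\sigma_2)^{-3},\ \delta^6=1\rangle.
\]
This is a central extension of $\mathrm{PSL}_2(\ZZ)$ by $\ZZ/6$, in agreement with \cite{Fra}. Replacing $\delta^6$ by $\delta^{2r}$ gives the group of $\Gr(3,3r)$ for every $r\ge3$.

In all these cases, arcs correspond to slopes $p/q\in\mathbb Q\cup\{\infty\}$, and $\alpha_0,\alpha_1,\alpha_2$ may be taken to be $\infty,0,1$. So there are exactly $2r$ spherical cluster variables for each slope. For the other slopes, Corollary \ref{cor:growth} gives
\[
\deg X+\deg X[-1]=\tfrac12\bigl(|p|+|q|+|p-q|\bigr).
\]
\end{example}

\begin{example}
For $\Gr(4,10)$ we have $d=2$, and the cone points have orders $2$ and $3$. The group is
\[
\cG=\langle\sigma_1,\rho,\delta\mid\rho^2\sigma_1=\sigma_1\rho^2,\ \rho^{10}=1,\ \delta\text{ central},\ \delta^2=\rho^{-4}\rangle,
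\]
a central extension of $\ZZ*\ZZ/2$ by $\ZZ/10$. The symmetry $\sigma_1$ sends $P_{1356}$ to $P_{2456}$, and sends $P_{1235}$ to $P_{1246}$. The objects of $P_{2456}$ and $P_{1235}$ are shifts of each other. So the arcs of $P_{1356}$, $P_{2456}$ and $P_{1246}$ are three consecutive members of one infinite orbit of the half twist $\tau_1$.
\end{example}

\end{document}
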